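\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fR}{\mathfrak{R}}

\title{Monogenic fields of even degree:\\ a short unconditional computation of the average $2$-torsion}
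\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of a corrected form of Siad's theorem on the average number of $2$-torsion elements in the class group, narrow class group and oriented class group of monogenised fields of even degree. We obtain the exact averages without assuming a tail estimate, and under a weaker hypothesis at $2$. They show that the bounds as originally printed are too small in one term, and they confirm the values later given by Swaminathan.

The cusp is cut off by counting lattice bases in two ways, and the $2$-adic mass is an average of Gauss sums. The tail estimate follows from Hecke's theorem that the class of the different is a square.
\end{abstract}

\tableofcontents

\section{Introduction}

For a quadratic field, Gauss's genus theory reads off the $2$-torsion in the narrow class group from the ramified primes. In higher even degree ramification accounts for only part of the $2$-torsion, and one asks for its average size instead. The first results on this question are due to Siad \cite{SiadII}, who treated monogenised fields. He gave upper bounds, with equality conditional on a tail estimate.

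We give a much shorter proof of his main theorem, with one term corrected and with the tail estimate proved. The simplest case is the following.

\begin{thm}\label{simple}
Let $n\ge4$ be even. Among monogenised $S_n$-fields of signature $(r_1,r_2)$ and squarefree discriminant, ordered by naive height, the class group has on average exactly $1+4/2^{r_1+r_2}$ elements of order dividing $2$. In particular, those with odd class number have lower density at least $1-4/2^{r_1+r_2}$.
\end{thm}

\subsection{Class group heuristics}

In odd degree, the Cohen--Lenstra--Martinet--Malle heuristics predict that the $2$-torsion in the class group has average size $1+2^{1-r_1-r_2}$. Ho--Shankar--Varma \cite{HSV} obtained this value, as a conditionally sharp upper bound, for fields defined by binary forms. For monogenised fields the second term doubles. This was discovered in degree $3$ by Bhargava--Hanke--Shankar \cite{BHS}, and extended to all odd degrees, again as a conditionally sharp bound, by Siad \cite{SiadI}.

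In even degree the heuristics do not apply, because a rational prime may generate the square of an ideal. Siad \cite{SiadII} measured the effect of such primes, and Swaminathan \cite{Swam} extended his results to binary forms with any fixed leading coefficient by reducing to his orbit count. These are the closest earlier works. Both leave the tail estimate as a conjecture; the case $n=4$ is announced in \cite{SiadII}.

\subsection{Preliminary definitions}

Fix an even integer $n\ge4$ and put $N=n(n+1)/2$. Let $U$ be the space of polynomials $f=x^n+a_1x^{n-1}+\dots+a_n$, with discriminant $\Delta(f)$ and height $H(f)=\max|a_i|^{1/i}$. A \emph{monogenised field} is a number field $K$ with a generator $\alpha$ of its ring of integers, taken up to isomorphism and up to $\alpha\mapsto\alpha+m$ with $m\in\Z$. Its \emph{naive height} is the height of the minimal polynomial of the translate of $\alpha$ whose trace lies in $[0,n)$.\footnote{This is the convention of \cite[\S2.1]{SiadII}. Identifying $\alpha$ with $-\alpha$ as well pairs off classes of asymptotically equal height, and does not change the averages.}

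A separable $f\in U(\Z_p)$ is \emph{maximal} if $\Z_p[x]/(f)$ is a maximal order. It is \emph{evenly ramified} if, in addition, all its ramification indices are even, that is, if it is a square modulo $p$.

\begin{defn}
An \emph{acceptable collection} $(\Sigma_p)_p$ consists of non-empty, open, translation-invariant sets $\Sigma_p\subset U(\Z_p)$ of maximal polynomials, with boundary of measure $0$, such that for large $p$ the set $\Sigma_p$ contains every $f$ with $p^2\nmid\Delta(f)$. The associated \emph{acceptable family} $\fR$ of signature $(r_1,r_2)$ consists of the monogenised $S_n$-fields of that signature whose polynomials lie in every $\Sigma_p$. We write $r_p(\fR)$ for the proportion of $\Sigma_p$ that is evenly ramified, and put
\[
P_+=\prod_{p\ne2}\bigl(1+r_p(\fR)\bigr),\qquad
P_-=\prod_{p\ne2}\bigl(1+(-1)^{\frac{p-1}2}r_p(\fR)\bigr).
\]
\end{defn}

The products converge since $r_p(\fR)=O(p^{-n/2})$. The \emph{oriented class group} $\Cl^*(K)$ is the group of pairs $(I,\pm1)$, with $I$ a fractional ideal, modulo the pairs $((\kappa),\operatorname{sgn}\Nm\kappa)$ for $\kappa\in K^\times$. We write $\Cl_2$, $\Cl_2^+$ and $\Cl_2^*$ for the $2$-torsion in the ordinary, narrow and oriented class groups, and $\Avg(\,\cdot\,,\fR)$ for the average size over $\fR$ ordered by naive height.

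\subsection{Outline of the results}

\begin{thm}[Main theorem]\label{main}
Let $\fR$ be an acceptable family of signature $(r_1,r_2)$ such that no element of $\Sigma_2$ is evenly ramified. If $r_1=0$, then
\begin{equation}\label{e1}
\Avg(\Cl_2,\fR)=\Avg(\Cl_2^+,\fR)=\frac12\Avg(\Cl_2^*,\fR)
=P_+\Bigl(1+\frac2{2^{r_2}}\Bigr)+\frac{2P_+}{2^{r_2}}.
\end{equation}
If $r_1>0$, then
\begin{align}
\Avg(\Cl_2^*,\fR)&=P_+\Bigl(1+\frac2{2^{r_1+r_2-1}}\Bigr)+\frac{2P_+}{2^{r_1+r_2-1}},\label{e2}\\
\Avg(\Cl_2^+,\fR)&=P_+\Bigl(1+\frac2{2^{n/2}}\Bigr)+\frac{P_+}{2^{r_2}},\label{e3}\\
\Avg(\Cl_2,\fR)&=\frac{P_-}2+P_+\Bigl(\frac12+\frac2{2^{r_1+r_2}}\Bigr)+\frac{2P_+}{2^{r_1+r_2}}.\label{e4}
\end{align}
\end{thm}

This covers all the families of \cite{SiadII}, where $2$ is unramified and $\Sigma_2$ is defined modulo $2$.

\begin{rem}[The correction]\label{correction}
In \cite[Theorem 9]{SiadII}, the last fraction in each of \eqref{e1}--\eqref{e4} has numerator $1$. \emph{That statement is false as printed}: by Theorem \ref{main}, each of its upper bounds is smaller than the true average, except for \eqref{e3} when $P_+=1$. The reason is that the cusp contains an orbit for each squarefree integer that generates the square of an ideal, for instance $-1$, while \cite{SiadII} counts only the orbit of $1$ there. All the other terms agree. The values \eqref{e1}, \eqref{e3} and \eqref{e4} appear in \cite[Theorem 5]{Swam} as upper bounds, with conditional equality.
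\end{rem}

\subsection{Strategy}

We keep the framework of \cite{SiadII}. By Wood's parametrisation \cite{Wood}, the objects to be counted are unimodular lattices with a self-adjoint operator. As in \cite{BHS,SiadI}, we count operators on one lattice at a time and sum over a genus. Three steps are different.

\emph{The cusp.} Each object has a natural Euclidean norm, the reduction covariant studied by Laga--Thorne \cite{LT}. We bound the number of objects with given successive minima by the number of possible Gram matrices divided by the number of short bases. One inequality then treats all lattices at once. It replaces the Siegel sets, averaging, Davenport's lemma and case-by-case induction of \cite[\S4]{SiadII}, and the estimate imported there from Shankar--Wang \cite{SW}. It also applies to the distinguished orbits, and shows that almost all those in the cusp lie at its very end, in agreement with the finer results of \cite{SSSV}.

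\emph{The sieve.} Suppose that $f$ is not maximal at $p$. By Hecke's theorem, the maximal order still has self-dual ideals, as many as it has Selmer classes. On these ideals a root of $f$ acts without a cyclic vector modulo $p$. This is a condition of codimension $2$, so Ekedahl's sieve applies. We obtain the tail estimate for orbits in the form we need, and also the count of the fields themselves, which \cite{SiadII} quotes from Bhargava--Shankar--Wang \cite{BSW}. The idea of lifting $f$ to an orbit whose discriminant is strongly divisible by $p^2$ is from \cite{BSW}, where the lift is distinguished and Ekedahl's sieve is not available. Building orbits from square roots of the inverse different is due to Swaminathan \cite{Swam}. We have not seen the two ideas combined.

\emph{The masses.} We compute the $2$-adic mass of each polynomial directly, with no need for the volumes of $2$-adic orthogonal groups. By fixing the signs of a Selmer class, we treat all three class groups in a single count.

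Beyond basic algebraic number theory, we quote only classical results: Minkowski's second theorem, Hecke's theorem, Ekedahl's sieve, the local classification of unimodular lattices, and Siegel's mass formula. Each is stated where it is used.

\subsection{Organisation of the paper}

Section \ref{s:param} gives the parametrisation. Sections \ref{s:red} and \ref{s:cusp} deal with the cusp, and Section \ref{s:sieve} proves the tail estimate. Sections \ref{s:measure} and \ref{s:mass} compute the local densities, and Section \ref{s:stat} proves Theorems \ref{simple} and \ref{main}.

\section{The parametrisations}\label{s:param}

\subsection{Selmer groups}

For a number field $K$ with ring of integers $\OO$, let $\Sel(K)\subset K^\times/K^{\times2}$ be the group of classes $\delta$ such that $(\delta)$ is the square of an ideal. Let $\Sel^*(K)$ be the subgroup of classes of positive norm, and $\Sel^+(K)$ that of totally positive classes.

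\begin{lem}\label{selmer}
We have $|\Sel|=2^{r_1+r_2}|\Cl_2|$, $\ |\Sel^*|=2^{r_1+r_2-1}|\Cl_2^*|$ and $|\Sel^+|=2^{r_2}|\Cl_2^+|$.
\end{lem}

\begin{proof}
The group $\Sel$ is an extension of $\Cl_2$ by $\OO^\times/\OO^{\times2}$, which has order $2^{r_1+r_2}$. Let $\mathcal I$ be the group of fractional ideals, and let $K^\times\to\{\pm1\}^e$ be the sign of the norm ($e=1$) or the vector of signs at the real places ($e=r_1$). The cokernel $C$ of $K^\times\to\mathcal I\times\{\pm1\}^e$ is $\Cl^*$ or $\Cl^+$ respectively. With $S=\Sel^*$ or $\Sel^+$, the kernel--cokernel sequence of $K^\times/K^{\times2}\to\mathcal I/\mathcal I^2\times\{\pm1\}^e\to\mathcal I/\mathcal I^2$ is
\[
1\to S\to\Sel\to\{\pm1\}^e\to C/C^2\to\Cl/\Cl^2\to1 .
\]
Hence $|S|=2^{r_1+r_2-e}|C[2]|$.
\end{proof}

\subsection{Lattices with a self-adjoint operator}

Let $Z$ be $\Z$, $\Z_p$ or $\R$. A \emph{lattice} is a free $Z$-module of rank $n$ with a unimodular symmetric bilinear form $\langle\,,\rangle$. A \emph{pair} $(L,T)$ is a lattice with a self-adjoint endomorphism whose characteristic polynomial $f=f_T$ is separable.

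Write $R=Z[x]/(f)=Z[\theta]$ and $K=R\otimes\Q$. Let $\tau(z)$ be the coefficient of $\theta^{n-1}$ in $z\in K$, so that $\tau(z)=\Tr(z/f'(\theta))$ by Euler's formula. The Gram matrix of $\tau(xy)$ in the power basis has ones on the antidiagonal and zeros above it. Thus $R$ is self-dual for this form, with determinant $(-1)^{n/2}$.

\begin{prop}[Wood \cite{Wood}]\label{param}
Every pair with polynomial $f$ is isomorphic to one of the form $(I,\delta)$: here $\delta\in K^\times$, the module is a fractional $R$-ideal $I$ that is self-dual for $\langle x,y\rangle=\tau(\delta xy)$, and $T$ is multiplication by $\theta$. The isomorphisms between such pairs are the multiplications $\kappa\colon(I,\delta)\to(\kappa I,\kappa^{-2}\delta)$ with $\kappa\in K^\times$.
\end{prop}

\begin{proof}
As $f$ is separable, $L\otimes\Q$ is a free $K$-module of rank one, which we identify with $K$. Self-adjointness gives $\langle x,y\rangle=\langle1,xy\rangle$, and every linear form on $K$ is $\tau(\delta\,\cdot)$ for a unique $\delta$. An isomorphism of pairs is $K$-linear, so it is a multiplication.
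\end{proof}

If $I$ is invertible, self-duality means $\delta I^2=R$. So if $Z=\Z$ and $R$ is the ring of integers of a field $K$, the pairs are indexed by $\Sel(K)$. A pair over $\Z$ with irreducible polynomial has automorphism group $\{\pm1\}$. If $Z=\R$, or if $Z=\Z_p$ and $f$ is maximal, the pairs are the $(R,\delta)$ with $\delta\in R^\times/R^{\times2}$. They have determinant $(-1)^{n/2}\Nm\delta$ and automorphism group $R^\times[2]$.

The \emph{sign} of a pair over $\Z$ or $\R$ is the vector $\sigma\in\{\pm1\}^{r_1}$ of signs of $\delta$ at the real roots $\theta_1>\dots>\theta_{r_1}$ of $f$. Since $f'(\theta_j)$ has sign $(-1)^{j-1}$ and complex places give hyperbolic planes, the signature of $L$ (positive minus negative eigenvalues) is
\begin{equation}\label{sign}
s=\sum_j(-1)^{j-1}\sigma_j .
\end{equation}
It is even, and $\operatorname{sgn}\Nm\delta=\prod_j\sigma_j=(-1)^{s/2}$.

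The next statement does not require $R$ to be maximal.

\begin{prop}\label{hecke}
Let $f\in U(\Z)$ be irreducible, and let $\OO$ be the ring of integers of $K$. Up to isomorphism there are exactly $|\Sel(K)|$ pairs $(I,\delta)$ with polynomial $f$ in which $I$ is a fractional $\OO$-ideal.
\end{prop}

\begin{proof}
For such $I$, self-duality means $\delta I^2=f'(\theta)\mathfrak d^{-1}$, where $\mathfrak d$ is the different of $\OO$. Hecke's theorem \cite[Theorem 176]{Hecke} says that the class of $\mathfrak d$ is a square in $\Cl(K)$, so a solution exists. Now $\delta$ determines $I$, and the possible classes of $\delta$ form a coset of $\Sel(K)$ in $K^\times/K^{\times2}$.
\end{proof}

\section{Reduction theory}\label{s:red}

For $X\ge2$, let $\PP(X)$ be the set of isomorphism classes of pairs over $\Z$ whose polynomial is irreducible and has all its roots of absolute value at most $X$. In this section and the next, implied constants depend only on $n$.

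Given a real pair, split a vector $x$ into its components $x_1,\dots,x_n$ in the complex eigenspaces of $T$, and put
\begin{equation}\label{norm}
h_T(x)=\|x\|^2=\sum_{j=1}^n|\langle x_j,x_j\rangle|=\sum_{\iota\colon K\to\CC}\bigl|\iota\bigl(\delta x^2/f'(\theta)\bigr)\bigr|
\end{equation}
(compare \cite[\S3.4]{LT}). This positive definite form is a \emph{majorant}: it has an orthonormal basis in which $\langle\,,\rangle$ is diagonal with entries $\pm1$. Indeed, in a suitable coordinate $w$ the two quadratic forms are $w^2$ and $\pm w^2$ at a real place, and $|w|^2$ and $\operatorname{Re}w^2$ at a complex place. So for $(L,T)\in\PP(X)$ the lattice $L$ has covolume $1$, and
\[
|\langle x,y\rangle|\le\|x\|\,\|y\|,\qquad\|Tx\|\le X\|x\| .
\]

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $L$. Minkowski's second theorem gives $\lambda_1\cdots\lambda_n\asymp1$, and $L$ has a \emph{short basis}, meaning one with $\|e_i\|\ll\lambda_i$ \cite[Chapters V and VIII]{Cassels}. In a short basis, the symmetric integer matrices $A=(\langle e_i,e_j\rangle)$ and $B=(\langle e_i,Te_j\rangle)$ determine the pair and satisfy
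\begin{equation}\label{entries}
a_{ij}\ll\lambda_i\lambda_j,\qquad b_{ij}\ll X\lambda_i\lambda_j .
\end{equation}

\begin{lem}\label{minima}
For a pair in $\PP(X)$ we have $\lambda_i\lambda_{n+1-i}\asymp1$ and $\lambda_{k+1}\le X\lambda_k$.
\end{lem}

\begin{proof}
Choose independent $v_i\in L$ with $\|v_i\|=\lambda_i$. Subspaces of dimensions $i$ and $n+1-i$ cannot be orthogonal, so some integer $\langle v_a,v_b\rangle$ with $a\le i$ and $b\le n+1-i$ is non-zero. Thus each $\lambda_i\lambda_{n+1-i}$ is at least $1$, while the product of these numbers is bounded. For $k<n$, irreducibility shows that some $Tv_a$ with $a\le k$ lies outside the span of $v_1,\dots,v_k$. It has length at most $X\lambda_k$.
\end{proof}

\begin{defn}
Put $\Lambda=\lambda_n/\lambda_1$, so that $\Lambda\asymp\lambda_n^2\asymp\lambda_1^{-2}$ and $1\le\Lambda\le X^{n-1}$. Let $Y\ge1$, and let $X$ be large in terms of $Y$. A pair in $\PP(X)$ lies in the \emph{main body} if $\Lambda\le Y$, in the \emph{tip} of the cusp if $\Lambda\ge X^{n-1}/Y$, and in the \emph{neck} of the cusp otherwise.
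\end{defn}

By \eqref{entries}, every pair in the main body is represented by matrices with
\begin{equation}\label{body}
A=O(Y),\qquad B=O(XY).
\end{equation}

\begin{lem}\label{tip}
Every pair in the tip has the form $(I,d)$, where $d$ is a non-zero integer with $|d|\ll Y$ and $R\subset I\subset d^{-1}R$.
\end{lem}

\begin{proof}
A shortest vector $v$ satisfies $\langle v,T^kv\rangle\ll X^k/\Lambda\le YX^{k-n+1}$. These integers therefore vanish for $k\le n-2$, and $d=\langle v,T^{n-1}v\rangle$ is $O(Y)$. Identify $L\otimes\Q$ with $K$ so that $v=1$. Then $\langle1,z\rangle=d\,\tau(z)$, so $\delta=d$. We have $R\subset I$, and taking duals gives $I\subset d^{-1}R$.
\end{proof}

\section{Cutting off the cusp}\label{s:cusp}

\begin{thm}\label{neck}
The neck contains $O\bigl(X^NY^{-1/4}+X^{N-1}(\log X)^{n-1}\bigr)$ pairs.
\end{thm}

\begin{proof}
Write $\mu_{i,k}=\lambda_k/\lambda_i$. Divide $\PP(X)$ into classes according to the powers of two $t_1,\dots,t_{n-1}\in[1,X]$ with $t_k\le\mu_{k,k+1}<2t_k$. Within a class, each $\lambda_i$ is fixed up to a bounded factor.

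A short basis remains short when each $e_k$ is replaced by $e_k+\sum_{i<k}c_{ik}e_i$ with $0\le c_{ik}\le\mu_{i,k}$. As its only automorphisms are $\pm1$, each pair gives $\gg\prod_{i<k}\mu_{i,k}$ different $(A,B)$ satisfying \eqref{entries}. The size of the class is therefore
\begin{equation}\label{double}
\ll\ \prod_{i\le j}\max(1,\lambda_i\lambda_j)\max(1,X\lambda_i\lambda_j)\Big/\prod_{i<k}\mu_{i,k}.
\end{equation}
In the numerator, use $\max(1,u)=u\max(1,u^{-1})$, together with $\prod_{i\le j}\lambda_i\lambda_j\asymp1$ and $(\lambda_i\lambda_j)^{-1}\asymp\mu_{i,n+1-j}$. In the denominator, use $\mu_{i,k}\asymp\mu_{n+1-k,n+1-i}$ for the terms with $i+k>n+1$. Up to bounded factors, the numerator and denominator become
\[
X^N\prod_{i<k\le n+1-i}\mu_{i,k}\max(1,\mu_{i,k}/X)
\qquad\text{and}\qquad
\prod_{i<k\le n+1-i}\mu_{i,k}\prod_{i<k\le n-i}\mu_{i,k},
\]
where the products run over both $i$ and $k$. Hence \eqref{double} is $\asymp X^N\rho_1\cdots\rho_{n/2}$, where
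\[
\rho_i=\max(1,\mu_{i,n+1-i}/X)\Big/\prod_{k=i+1}^{n-i}\min(\mu_{i,k},X).
\]
Lemma \ref{minima} gives $\min(\mu_{i,k},X)\ge\mu_{k-1,k}$. So the denominator of $\rho_i$ is at least $\mu_{i,n-i}$, which is at least the numerator. Thus $\rho_i\le1$ for every $i$.

The saving comes from $\rho_1$. If $\mu_{1,3}\le X$, its denominator is at least
\[
\mu_{1,2}\,\mu_{1,3}\prod_{k=4}^{n-1}\mu_{k-1,k}=\mu_{1,2}\,\mu_{1,n-1}\asymp\Lambda,
\]
so $\rho_1\ll\Lambda^{-1}+X^{-1}$. If $\mu_{1,3}>X$, then $\rho_1=\Lambda/(\mu_{1,2}X^{n-2})$. Since $\Lambda\le\mu_{1,2}X^{n-3}\mu_{n-1,n}\asymp\mu_{1,2}^2X^{n-3}$, we get $\rho_1\ll(\Lambda/X^{n-1})^{1/2}$. Now $\Lambda\asymp\prod t_k$, so in both cases a class that meets the neck has
\[
\rho_1\ll Y^{-1/2}\prod_kt_k^{-1/2}+X^{-1}+Y^{-1/4}\prod_k(t_k/X)^{1/4}.
\]
Summing over the $t_k$ proves the theorem.
\end{proof}

\section{Sieving to acceptable collections}\label{s:sieve}

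We call a quantity $E(M,X)\ge0$ \emph{negligible} if $\lim_{M\to\infty}\limsup_{X\to\infty}X^{-N}E(M,X)=0$.

\subsection{Strong divisibility}

Let $D$ be an integer polynomial in $m$ variables. As in \cite{BSW}, we say that $p^2$ \emph{strongly divides} $D(a)$ if $p^2\mid D(a')$ for all $a'\equiv a\pmod p$. This forces $D$ and its partial derivatives to vanish at $a$ modulo $p$. The following is therefore contained in \cite[Lemma 5.1 and the proof of Theorem 3.2]{Poonen}.

\begin{thm}[Ekedahl \cite{Ekedahl}, Poonen \cite{Poonen}]\label{ekedahl}
Let $D$ be irreducible over $\Q$.
\begin{enumerate}
\item[(a)] In boxes centred at $0$ whose sides all tend to infinity, the points $a\in\Z^m$ such that $p^2$ strongly divides $D(a)$ for some $p>M$ have upper density tending to $0$ as $M\to\infty$.
\item[(b)] The proportion of $(\Z/p^2\Z)^m$ on which $D$ vanishes is $O(p^{-2})$.
\end{enumerate}
\end{thm}

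For a lattice $L$ over $\Z$ with Gram matrix $A$, let $V$ be the space of self-adjoint operators $T=A^{-1}B$, with the $N$ coordinates $b_{ij}$, $i\le j$. Put $\Delta(T)=\Delta(f_T)$.

Theorem \ref{ekedahl} applies to $\Delta$ on $U$, which is irreducible over $\CC$. It also applies on $V$. To see this, identify $V(\CC)$ with the symmetric matrices. The group $\SO_n(\CC)$ is connected and has no non-trivial characters, so it fixes every factor of $\Delta(T)$. An invariant polynomial is determined by its restriction to the diagonal matrices, and this restriction is symmetric. So every factor is a polynomial in the coefficients of $f_T$, and $\Delta(T)$ is irreducible.

\begin{lem}\label{strong}
Let $(L,T)$ be a pair over $\Z$ with polynomial $f$.
\begin{enumerate}
\item[(a)] If $L\otimes\Z_p$ is not free over $R\otimes\Z_p$, then $p^2$ strongly divides $\Delta(T)$.
\item[(b)] If $f$ is maximal at $p>n$ and $p^2\mid\Delta(f)$, then $p^2$ strongly divides $\Delta(f)$, and hence $\Delta(T)$.
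\end{enumerate}
\end{lem}

\begin{proof}
(a) By Nakayama's lemma, freeness is equivalent to $T$ having a cyclic vector in $L/pL$. So it fails for every $T'\equiv T\pmod p$. But if $p^2\nmid\Delta(T')$, then $\Z_p[T']$ is a maximal order, and its fractional ideals are free.

(b) The ramification is tame, so the algebra $\F_p[x]/(f,f')$ has dimension $v_p(\Delta(f))\ge2$. For any $g\equiv f\pmod p$ it is a quotient of $\Z_p[x]/(g,g')$, which has length $v_p(\Delta(g))$.
\end{proof}

\subsection{The tail estimate}

\begin{prop}\label{key}
The sum of $|\Sel(K)|$ over the irreducible $f\in U(\Z)$ that have roots bounded by $X$ and fail to be maximal at some $p>M$ is negligible.
\end{prop}

\begin{proof}
By Proposition \ref{hecke}, the sum counts pairs $(I,\delta)\in\PP(X)$ with such a polynomial in which $I$ is an $\OO$-ideal. If $f$ is not maximal at $p$, then $I\otimes\Z_p$ is not free over $R\otimes\Z_p$, since its ring of multipliers is larger.

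Fix $Y$. For $M$ large in terms of $Y$, Lemma \ref{tip} shows that none of these pairs lies in the tip. Those in the main body are negligible in number, by Lemma \ref{strong}(a) and Theorem \ref{ekedahl}(a) applied to each of the finitely many $A$ in \eqref{body}. The neck contains $O(X^NY^{-1/4})+o(X^N)$ pairs, and $Y$ is arbitrary.
\end{proof}

Let $\mathcal W(M,X)$ be the set of irreducible $f\in U(\Z)$ with roots bounded by $X$ such that $p^2\mid\Delta(f)$ for some $p>M$.

\begin{thm}[Tail estimate]\label{tail}\leavevmode
\begin{enumerate}
\item[(a)] The size of $\mathcal W(M,X)$ is negligible.
\item[(b)] For fixed $Y$, the number of pairs in the main body whose polynomial lies in $\mathcal W(M,X)$ and is maximal at all $p\le M$ is negligible.
\end{enumerate}
\end{thm}

Part (a) was first proved, with a power saving, in \cite{BSW}.

\begin{proof}
Assume that $M>n$. (a) By Lemma \ref{strong}(b), each $f\in\mathcal W(M,X)$ is covered either by Proposition \ref{key} or by Theorem \ref{ekedahl}(a).

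(b) Represent the pairs by matrices as in \eqref{body}. By Theorem \ref{ekedahl}(a), we may discard those for which $p^2$ strongly divides $\Delta(T)$ for some $p>M$. We may also discard those with $p^2\mid\Delta(T)$ for some $M<p\le\sqrt X$: counting in residue classes modulo $p^2\le X$, Theorem \ref{ekedahl}(b) bounds their number by $O_Y(X^N/M)$.

Let $(I,\delta)$ be a remaining pair. The ideal $I$ is locally free, by maximality at $p\le M$ and by Lemma \ref{strong}(a) at $p>M$. By Lemma \ref{strong}(b), $f$ is one of the polynomials of Proposition \ref{key}. It therefore suffices to show that each $f$ carries $O(|\Sel(K)|)$ remaining pairs.

The pairs with $I$ invertible number $|R^\times/R^{\times2}|\,|\Pic(R)[2]|=2^{r_1+r_2}|\Pic(R)[2]|$. The kernel of $\Pic(R)\to\Cl(K)$ is a finite quotient of $\prod_p(\OO\otimes\Z_p)^\times$, where $p$ runs over the primes at which $f$ is not maximal \cite[\S I.12]{Neukirch}. These primes exceed $\sqrt X$ and divide $\Delta(f)\ll X^{n(n-1)}$, so there are $O(1)$ of them. They are odd, so each factor has at most $2^n$ square classes. Hence $|\Pic(R)[2]|\ll|\Cl_2(K)|$, as required.
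\end{proof}

\section{Change of measure formula}\label{s:measure}

Let $L$ be a lattice over $\Z$ with Gram matrix $A$, let $G$ be its orthogonal group, and let $\pi\colon V\to U$ be the map $T\mapsto f_T$. The Lie algebra of $G$ consists of the $\xi$ for which $A\xi$ is skew-symmetric. Over $\R$ and $\Q_p$ we use the measures defined by $dT=\bigwedge_{i\le j}db_{ij}$, by $df=\bigwedge da_i$, and by the invariant form $dg$ that equals $\bigwedge_{i<j}d(A\xi)_{ij}$ at the identity. The next formula is of the type introduced in \cite[\S3.4]{BS}; here its constant is $1$.

\begin{prop}\label{measure}
For $Z=\R$ or $\Z_p$ and measurable $\phi\ge0$ on $V(Z)$, we have
\[
\int_{V(Z)}\phi(T)\,dT=\int_{\substack{f\in U(Z)\\\Delta(f)\ne0}}\ \sum_{T\in G(Z)\backslash\pi^{-1}(f)}\frac1{|\Stab_{G(Z)}(T)|}\int_{G(Z)}\phi(gTg^{-1})\,dg\,df .
\]
\end{prop}

\begin{proof}
By Fubini's theorem, it suffices to check that $\pi$ is a submersion at each separable $T$, and that the form $dT/df$ on the fibre pulls back to $\pm dg$ under the orbit map. We may do this over an algebraic closure, in an orthonormal eigenbasis of $T$. The change of basis $u$ multiplies $dT$ by $(\det u)^{n+1}$ and $dg$ by $(\det u)^{n-1}$, and $(\det u)^2=\pm1$. So we may assume that $A=1$ and $T=\operatorname{diag}(\theta_1,\dots,\theta_n)$.

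The orbit map then has derivative $\xi\mapsto((\theta_j-\theta_i)\xi_{ij})$, onto the off-diagonal entries. The derivative of $\pi$ kills these entries, and on the diagonal it is the derivative of the map from roots to coefficients. Both Jacobians equal $\pm\prod_{i<j}(\theta_i-\theta_j)$, and they cancel.
\end{proof}

In particular, preimages of null sets under $\pi$ are null. To sum over lattices we use the fact that $\SO$ has Tamagawa number $2$ \cite{Weil}, in the following form.

\begin{thm}[Siegel's mass formula]\label{siegel}
As $L$ runs over the finitely many isometry classes in a genus,
\[
\sum_L\Vol\bigl(G(\Z)\backslash G(\R)\bigr)\prod_p\tfrac12\Vol\bigl(G(\Z_p)\bigr)=2,
\]
and the product converges absolutely.
\end{thm}

To pass from $\SO$ to $G$, note that each $G(\Z_p)$ contains a reflection. A class with no automorphism of determinant $-1$ splits into two proper classes, but its real volume is also doubled.

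\section{The local masses}\label{s:mass}

A lattice over $\Z$ or $\Z_2$ is \emph{odd} if some $\langle x,x\rangle$ is odd. We use three standard facts about unimodular lattices of rank $n$ \cite[Chapter 15, \S7]{CS}.
\begin{itemize}
\item For odd $p$, a lattice over $\Z_p$ is determined by its determinant modulo squares.
\item An odd lattice over $\Z_2$ has a diagonal form $\langle u_1,\dots,u_n\rangle$, and is determined by $\prod u_j$ and $\sum u_j$ modulo $8$.
\item The odd lattices over $\Z$ of signature $s$ form a single genus, that of $\langle1\rangle^{(n+s)/2}\oplus\langle-1\rangle^{(n-s)/2}$.
\end{itemize}

Let $L$ lie in this genus. For maximal $f\in U(\Z_p)$, choose $\delta\in R^\times$ at random according to Haar measure, and define the \emph{local mass}
\[
m_p(f)=2\,|2|_p^{-n}\operatorname{Prob}\bigl((R,\delta)\text{ is isometric to }L\otimes\Z_p\bigr).
\]
The group $R^\times$ is the product of a finite group and $\Z_p^n$, so $|R^\times/R^{\times2}|=|2|_p^{-n}|R^\times[2]|$. Proposition \ref{measure} therefore gives
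\begin{equation}\label{density}
\Vol\bigl(\pi^{-1}(\Sigma_p)\bigr)=\tfrac12\Vol\bigl(G(\Z_p)\bigr)\int_{\Sigma_p}m_p(f)\,df .
\end{equation}

\subsection{Odd primes}

\begin{lem}\label{oddmass}
For odd $p$, we have $m_p(f)=1+\bigl(\frac{-1}p\bigr)^{s/2}$ if $f$ is evenly ramified, and $m_p(f)=1$ otherwise.
\end{lem}

\begin{proof}
Comparing determinants, the condition on $\delta$ is that $(-1)^{s/2}\Nm\delta$ be a square. Modulo $p$, the norm of $\delta$ is the product of the norms of its images in the residue fields, each raised to the ramification index. So $\Nm\delta$ is always a square if $f$ is evenly ramified, and it is equidistributed in the two square classes otherwise.
\end{proof}

\subsection{The $2$-adic mass}

\begin{prop}\label{twomass}
Let $f\in U(\Z_2)$ be maximal and not evenly ramified. Then every lattice $(R,\delta)$ is odd, and
\[
m_2(f)=2^{n-2}\bigl(1+2^{1-n/2}\cos(\pi s/4)\bigr).
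\]
\end{prop}

\begin{proof}
Some factor of $R$ is tamely ramified, so there is a $y\in R$ with $\Tr y=1$. On an even lattice $A^{-1}$ has even diagonal, so every self-adjoint operator $A^{-1}B$ has even trace. Multiplication by $y$ thus shows that $(R,\delta)$ is odd.

Put $\zeta=e^{\pi i/4}$, and consider the classical Gauss sum (compare van der Blij \cite{vdB})
\[
\gamma(\delta)=2^{-n/2}\sum_{x\in R/2R}i^{\,\tau(\delta x^2)} .
\]
Diagonalise $(R,\delta)$ with entries $u_j\equiv\pm1+4k_j\pmod8$, and let $t$ be the number of minus signs. Then $\gamma=\prod(1+i^{u_j})/\sqrt2=\zeta^{n-2t}$, and modulo $8$ we have
\[
\prod u_j\equiv(-1)^t+4\sum k_j,\qquad\sum u_j\equiv n-2t+4\sum k_j .
\]
It follows that $(R,\delta)\cong L\otimes\Z_2$ if and only if $\gamma=\zeta^s$ and $\Nm\delta\equiv\pm1\pmod8$. It also follows that $\gamma^2=(-1)^{n/2+t}$ is the sign congruent to $\Nm\delta$ modulo $4$.

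Multiplying $\delta$ by $1+4y$ preserves $\gamma$ and multiplies $\Nm\delta$ by $5$ modulo $8$. As $\gamma$ and $\zeta^s$ are fourth roots of unity, the probability we want is
\[
\tfrac12\operatorname{Prob}(\gamma=\zeta^s)=\tfrac18\,\E\bigl[1+\zeta^{-s}\gamma+\zeta^{-2s}\gamma^2+\zeta^{s}\overline\gamma\,\bigr].
\]
Multiplying $\delta$ by $1+2y$ changes the sign of $\gamma^2$, so $\E[\gamma^2]=0$.

It remains to show that $\E[\gamma]=2^{-n/2}$, which is the term $x=0$. The set $R^\times$ is a union of additive cosets of the Jacobson radical $J$. So the term $x$ has mean zero unless the character $z\mapsto i^{\tau(zx^2)}$ is trivial on $J$, that is, unless $Jx^2\subset4R$. This inclusion says that $1+2v(x)\ge2v(2)$ for the normalised valuation $v$ of each factor of $R$, and so it forces $x\in2R$.
\end{proof}

\section{Statistical consequences}\label{s:stat}

Let $(\Sigma_p)_p$ be as in Theorem \ref{main}. We first average over polynomials, without identifying translates. Let $\Omega\subset U(\R)$ be a non-empty bounded open set, with boundary of measure $0$, of separable polynomials with $r_1$ real roots. Let $X\Omega$ be obtained by multiplying all roots by $X$; its volume is $X^N\Vol(\Omega)$. Let $\fR_\Omega(X)$ be the set of integer polynomials in $X\Omega$ that have Galois group $S_n$ and lie in every $\Sigma_p$. After rescaling $X$, we may assume that the polynomials in $\Omega$ have roots bounded by $1$.

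The Galois condition removes a set of density zero from $U(\Z)$, and also from $V(\Z)$, by van der Waerden's argument. Indeed, each separable factorisation type modulo $p$ has density bounded away from $0$ for large $p$. This holds in $U(\Z_p)$, and hence in $V(\Z_p)$ by \eqref{density}, Lemma \ref{oddmass} and the convergence in Theorem \ref{siegel}. So, outside a set of density zero, the Galois group meets every conjugacy class of $S_n$ and therefore equals $S_n$.

Imposing the conditions at $p\le M$, and letting $M\to\infty$ with Theorem \ref{tail}(a), we obtain
\begin{equation}\label{fields}
|\fR_\Omega(X)|\sim X^N\Vol(\Omega)\prod_p\Vol(\Sigma_p).
\end{equation}
The product is positive by Theorem \ref{ekedahl}(b).

\subsection{Selmer classes of a given sign}

\begin{thm}\label{signed}
Let $\sigma\in\{\pm1\}^{r_1}$, let $s$ be given by \eqref{sign}, and let $\pm$ be the sign of $(-1)^{s/2}$. Let $e(\sigma)$ be the number of elements of $\{1,-1\}$ whose sign vector is $\sigma$. As $X\to\infty$, the average over $\fR_\Omega(X)$ of the number of classes of sign $\sigma$ in $\Sel(K)$ tends to
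\[
2^{r_2}\bigl(1+2^{1-n/2}\cos(\pi s/4)\bigr)P_\pm+e(\sigma)P_+ .
\]
\end{thm}

\begin{proof}
We must count the pairs of sign $\sigma$ with polynomial in $\fR_\Omega(X)$. By Proposition \ref{twomass}, their lattices lie in the odd genus of signature $s$. Choose a continuous non-increasing function $\psi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We count the pairs with the weight $\Phi=\psi(\Lambda/Y)$ and then with the weight $1-\Phi$. In both counts $X\to\infty$ first, and then $Y\to\infty$.

\medskip\noindent\emph{The weight $\Phi$.}
Fix $L$ in the genus, and let $\mathcal H$ be the space of majorants of $L\otimes\R$. The group $G(\R)$ acts transitively on $\mathcal H$ with compact stabilisers, and $\Phi$ is a continuous $G(\Z)$-invariant function on $\mathcal H$. Its support is compact modulo $G(\Z)$. Indeed, a majorant with $\Lambda\le2Y$ is bounded in a short basis, whose Gram matrix $A$ lies in a finite set, and bases with the same $A$ are $G(\Z)$-equivalent. A partition of unity thus gives a continuous, compactly supported $\varphi\ge0$ on $\mathcal H$ with $\Phi(h)=\sum_{g\in G(\Z)}\varphi(gh)$.

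For $T\in V(\R)$, put $F(T)=\varphi(h_T)$ if $f_T\in\Omega$ and $T$ has sign $\sigma$, and $F(T)=0$ otherwise. Dividing $T$ by $X$ changes neither $h_T$ nor the sign. As stabilisers have order $2$, the weighted number of pairs on $L$ is
\begin{equation}\label{unfold}
2\sum_{\substack{T\in V(\Z)\\ f_T\in\fR_\Omega(X)}}F(T/X).
\end{equation}
The function $F$ has bounded support, because $F(T)\ne0$ implies that $T$ has norm at most $1$ for a majorant in a fixed compact set. It is bounded, and continuous outside the null set $\pi^{-1}(\partial\Omega)$. So it is Riemann integrable.

If we impose only the conditions $f_T\in\Sigma_p$ for $p\le M$, then \eqref{unfold} becomes a Riemann sum, asymptotic to $2X^N\int F\,dT\,\prod_{p\le M}\Vol(\pi^{-1}(\Sigma_p))$. The terms added in this way either fail the Galois condition, or come from the pairs of Theorem \ref{tail}(b) with $2Y$ in place of $Y$, each pair having total weight at most $1$. They are negligible, so we may let $M\to\infty$.

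Each $f\in\Omega$ carries one real orbit of sign $\sigma$, whose stabiliser has order $2^{r_1+r_2}$. For any $h\in\mathcal H$, Proposition \ref{measure} gives
\[
\int F\,dT=\frac{\Vol(\Omega)}{2^{r_1+r_2}}\int_{G(\R)}\varphi(gh)\,dg
=\frac{\Vol(\Omega)}{2^{r_1+r_2}}\int_{G(\Z)\backslash G(\R)}\Phi(gh)\,dg .
\]
The last integral increases to $\Vol(G(\Z)\backslash G(\R))$ as $Y\to\infty$. Now substitute \eqref{density}, sum over $L$ with Theorem \ref{siegel}, and divide by \eqref{fields}. By Lemma \ref{oddmass} and Proposition \ref{twomass}, the contribution to the average tends to
\[
\frac4{2^{r_1+r_2}}\prod_p\frac{\int_{\Sigma_p}m_p(f)\,df}{\Vol(\Sigma_p)}
=2^{r_2}\bigl(1+2^{1-n/2}\cos(\pi s/4)\bigr)P_\pm .
\]

\medskip\noindent\emph{The weight $1-\Phi$.}
A squarefree integer $d$ lies in $\Sel(K)$ exactly when all its prime factors are evenly ramified. Distinct $d$ give distinct classes, since an $S_n$-field has no quadratic subfield. Apply \eqref{fields} to the subfamilies that are evenly ramified at the primes dividing $d$. The average number of these classes with sign $\sigma$ and $|d|\le d_0$ then tends to
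\begin{equation}\label{rational}
e(\sigma)\sum_{\substack{1\le d\le d_0\\ d\text{ odd, squarefree}}}\ \prod_{p\mid d}r_p(\fR),
\end{equation}
which increases to $e(\sigma)P_+$ with $d_0$. The weight $1-\Phi$ is supported on the neck and the tip. By Theorem \ref{neck} and Lemma \ref{tip}, its contribution has upper limit at most $e(\sigma)P_++O(Y^{-1/4})$.

Conversely, fix $d$. Its pair $(I,d)$ has $I^2=d^{-1}R$, so $1\in I$, and \eqref{norm} gives
\[
\Lambda^{-1}\ll\|1\|^2=|d|\sum_{j=1}^n|f'(\theta_j)|^{-1}\ll|d|\,X^{(n-1)^2}/|\Delta(f)| .
\]
So $\Phi$ vanishes on this pair unless $\Delta(f)\ll|d|\,YX^{(n-1)^2}=o(X^{n(n-1)})$. This happens for only $o(X^N)$ polynomials in $X\Omega$, since $\Delta$ scales by $X^{n(n-1)}$ and its zero set is null. The contribution therefore has lower limit at least \eqref{rational} for every $d_0$, and hence at least $e(\sigma)P_+$.
\end{proof}

\subsection{Averages for the three class groups}

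\begin{proof}[Proof of Theorem \ref{main}]
We first pass to monogenised fields. For small real $\epsilon$, let $\Omega_\epsilon$ be the set of polynomials $g(x-t)$ with $-\epsilon<t<1+\epsilon$, where $g$ is separable with $r_1$ real roots, $a_1=0$ and $H(g)<1+\epsilon$. For each member of $\fR$ of height less than $X$, take its polynomial $f$ with trace in $[0,n)$, and form the $\lceil X\rceil$ translates $f(x-k)$ with $k\in\Z$ and $0\le k<X$. For $\epsilon>0$ and large $X$, the resulting set lies between $\fR_{\Omega_{-\epsilon}}(X)$ and $\fR_{\Omega_\epsilon}(X)$. Since $\Vol(\Omega_\epsilon)$ is continuous in $\epsilon$, Theorem \ref{signed} and \eqref{fields} show that the averages over $\fR$ are those of Theorem \ref{signed}.

If $r_1=0$, there is one sign vector, with $s=0$ and $e(\sigma)=2$. The groups $\Sel$, $\Sel^*$ and $\Sel^+$ coincide, and have average size $(2^{r_2}+2)P_++2P_+$.

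If $r_1>0$, then $e(\sigma)=1$ for the two constant vectors, which have $s=0$, and $e(\sigma)=0$ otherwise. The cosine vanishes for the $2^{r_1-1}$ vectors of negative norm, and \eqref{sign} gives $\sum_\sigma\cos(\pi s/4)=(2\cos\frac\pi4)^{r_1}=2^{r_1/2}$. Hence
\begin{align*}
\Avg(\Sel^+,\fR)&=2^{r_2}(1+2^{1-n/2})P_++P_+,\\
\Avg(\Sel^*,\fR)&=(2^{r_1+r_2-1}+2)P_++2P_+,\\
\Avg(\Sel,\fR)&=2^{r_1+r_2-1}P_-+(2^{r_1+r_2-1}+2)P_++2P_+ .
\end{align*}
Lemma \ref{selmer} now gives \eqref{e1}--\eqref{e4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Take $\Sigma_p=\{f:p^2\nmid\Delta(f)\}$ for every $p$. Even ramification at $p$ implies $p^{n/2}\mid\Delta(f)$, so it does not occur, and $P_+=P_-=1$. The average is given by \eqref{e1} or \eqref{e4}. A field with even class number has $|\Cl_2|\ge2$, which gives the density bound.
\end{proof}

\end{document}
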